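\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bL}{\mathbb L}
\newcommand{\ep}{\varepsilon}
\newcommand{\free}{\mathrm{free}}

\title{Roughness of the restricted solid-on-solid model\\ at its self-dual point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that integer-valued Lipschitz functions on $\Z^2$, with weight $(\sqrt5-1)/2$ per step, are delocalized: at large distance $r$, height differences have variance at least $0.21\log r$. Modulo $5$, the heights form a self-dual nearest-neighbour spin model, which we show to be massless. The proof is based on an uncertainty principle between the surface and its dual.
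\end{abstract}

\section{Introduction}

\subsection{Main results}

A random surface with integer heights is flat at low temperature. In two dimensions it is expected to become \emph{rough} when the temperature is raised, with a variance that grows like the logarithm of the distance. One of the simplest models of this transition is the \emph{restricted solid-on-solid} (RSOS) model. Its configurations are the integer-valued functions whose values at adjacent vertices differ by at most one, and each edge along which the height changes has a weight $x\in(0,1]$.

For small $x$ the variance is bounded (see for instance \cite{Kar}). Roughness has been proved on the triangular lattice and on planar lattices of degree three. On the square lattice, we know of no published proof of roughness for any value of $x$. We give one for
\[
x_*:=\frac{\sqrt5-1}{2}=0.618\ldots
\]

For a finite set $D\subset\Z^2$, let $\phi_D^0$ be the law of the model with $h=0$ outside $D$. Let $\mu$ be the ergodic gradient Gibbs measure of slope zero, which exists and is unique by a theorem of Sheffield (Theorem~\ref{thm:sheffield} below).

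\begin{thm}\label{thm:rsos}
For the RSOS model on $\Z^2$ with $x=x_*$,
\[
\liminf_{\|z\|\to\infty}\frac{\mu[(h_z-h_0)^2]}{\log\|z\|}>0.21 .
\]
Moreover, $\phi^0_{D_k}[h_0^2]\to\infty$ for every sequence of finite sets $D_k$ increasing to $\Z^2$.
\end{thm}

The Kosterlitz--Thouless theory predicts that the coefficient of the logarithm equals $2/\pi^2=0.2026\ldots$ at the roughening transition. Our bound exceeds this value, in agreement with the prediction that $x_*$ lies strictly inside the rough phase. The expected coefficient at $x_*$ is $5/(2\pi^2)=0.2533\ldots$

The model is the first in a family. Fix $M\ge1$ and set
\[
q:=4M+1,\qquad t:=2\pi/q,\qquad \omega:=e^{it}.
\]
Give each edge $uv$ the weight $w(h_u-h_v)$, where $w(k)=0$ for $|k|>M$ and
\begin{equation}\label{eq:w}
w(k):=\prod_{j=M+1}^{2M}\frac{\cos tk-\cos tj}{1-\cos tj}\qquad\text{for }|k|\le M .
\end{equation}
When $M=1$, this gives $w(0)=1$ and $w(\pm1)=x_*$. We keep the notation $\phi_D^0$ and $\mu$, and define
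\begin{equation}\label{eq:kappa}
\rho:=\begin{cases}3/4&\text{if }q=5,\\ (1+\tan\frac\pi q)^{-1/2}&\text{if }q>5,\end{cases}
\qquad\qquad \kappa:=\Big(\frac{\arccos\rho}{t}\Big)^2 .
\end{equation}

\begin{thm}\label{thm:main}
For every $M\ge1$,
\[
\liminf_{\|z\|\to\infty}\frac{\mu[(h_z-h_0)^2]}{\log\|z\|}\ \ge\ \frac{2\kappa}{\pi}.
\]
\end{thm}

The expected value of the limit is $q/(2\pi^2)$. The ratio of our bound to this value tends to $1$ as $M\to\infty$.

Now reduce the heights modulo $q$ and add an independent uniform element of $\Z_q:=\Z/q\Z$. This gives an infinite-volume limit of free measures of a nearest-neighbour $\Z_q$ ferromagnet, which is its own Kramers--Wannier dual. Its two-point function is
\[
G(z):=\mu[\cos t(h_z-h_0)].
\]
The next result says that this spin model has no long-range order, and yet has infinite susceptibility.

\begin{thm}\label{thm:spin}
For every $M\ge 1$ there is $C<\infty$ such that
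\[
0\le G(z)\le \frac{C}{\sqrt{\log(2+\|z\|)}}\quad\text{for all }z,\qquad\text{and}\qquad \sum_{z\in\Z^2}G(z)=\infty .
\]
\end{thm}

The strategy is as follows. The law of the increments along a diagonal can be written as $|\Psi|^2$, for a function $\Psi$ on a power of $\Z_q$. For the weights \eqref{eq:w}, the Fourier transform of $\Psi$ describes in the same way the increments of the same model on the dual lattice. A function and its Fourier transform cannot both be concentrated, and this forces fluctuations at every scale.

To state the resulting inequality, set $d_j:=h_{(j+1,j+1)}-h_{(j,j)}$. Call two finitely supported real sequences $(f_j)$ and $(g_j)$ \emph{linked} if there are integers $a<b$ such that $g_a=0$, $g_b=1$, and
\[
g_j=g_{j+1}\in\Z\qquad\text{for every $j$ with } f_j\ne\mathbf 1_{\{a\le j<b\}} .
\]
For example, two plateau functions are linked if the first rises from $0$ to $1$, then the second rises, then the first falls, and then the second falls.

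\begin{thm}\label{thm:uncertainty}
If $(f_j)$ and $(g_j)$ are linked, then
\[
\mu\Big[\Big(\sum_j f_jd_j\Big)^2\Big]+\mu\Big[\Big(\sum_j g_jd_j\Big)^2\Big]\ \ge\ 2\kappa .
\]
\end{thm}

The sequences may vary arbitrarily slowly. Theorem~\ref{thm:main} follows by summing this inequality over scales.

\subsection{Related results and open questions}

Fr\"ohlich and Spencer \cite{FS} proved roughness at high temperature for the discrete Gaussian and solid-on-solid models on $\Z^2$. Other proofs appear in \cite{AHPS,LO}. These results concern potentials without a hard constraint.

For Lipschitz functions on the triangular lattice, logarithmic delocalization is known for $x\in[1/\sqrt2,1]$ \cite{DGPS,GM,GL}, and a recent preprint \cite{OAI} obtains a Gaussian free field limit with an unspecified variance. Lammers \cite{Lam} proved delocalization on periodic planar graphs of degree three, and Karrila \cite{Kar} made it logarithmic on a class of such graphs. Lammers's argument uses an auxiliary percolation process which is no longer planar on $\Z^2$. Much is also known for the six-vertex height function on $\Z^2$ \cite{CPST,GL,DKLM}, but the proofs use its exact solvability or its symmetry between even and odd heights.

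The self-duality of the RSOS model at $x_*$ was observed by den Nijs \cite{dN}. If one assumes a Gaussian scaling limit, duality fixes its variance, which gives the expected values quoted above.

Self-dual $\Z_q$ models with $q\ge5$ have been predicted since around 1980 to be massless for suitable weights \cite{AK,Car,DMS}. Fr\"ohlich and Spencer \cite{FS} constructed a massless phase for large $q$. For $q=5$, give weights $1,x_1,x_2$ to the spin differences $0,\pm1,\pm2$. The self-dual line is then $x_1+x_2=x_*$. Its midpoint is the five-state Potts model, where the transition is of first order \cite{DGHMT}. Theorem~\ref{thm:spin} shows that its endpoint is massless.

The commutation of order and disorder variables goes back to Kadanoff and Ceva \cite{KC}, and Levin \cite{Lev} used it to constrain ground states of spin chains. In the physics of quantum chains, it is known that a $U(1)$ symmetry together with Kramers--Wannier duality yields a second $U(1)$ symmetry and is tied to criticality; see \cite{VOF,BL,PCS}. Theorem~\ref{thm:uncertainty} can be seen as a quantitative form of this mechanism for a classical surface. The uncertainty relation for two unitaries that we use is of the type studied in \cite{MS}.

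Our method treats one weight for each $M$. It also gives no matching upper bound on the variance. We therefore leave the following two questions open.

\begin{question}
Is the RSOS model on $\Z^2$ rough for all $x$ in a neighbourhood of $x_*$?
\end{question}

\begin{question}
Does the ratio in Theorem~\ref{thm:main} converge to $q/(2\pi^2)$?
\end{question}

\paragraph{Organisation of the paper}
Monotonicity and infinite-volume limits are discussed in Section~\ref{sec:2}. Theorem~\ref{thm:uncertainty} is proved in Section~\ref{sec:3}, and the remaining theorems are deduced from it in Section~\ref{sec:4}.

\section{Preliminaries}\label{sec:2}

For a finite connected graph $\mathcal G$, possibly with multiple edges, let $\phi_{\mathcal G}$ be the law on integer-valued functions modulo constants with weight
\[
\mathsf w(h):=\prod_{uv}w(h_u-h_v).
\]
The measure $\phi_D^0$ is of this form, since one may identify all vertices outside $D$.

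For $s\in\Z_q$, let $[s]$ be its representative in $\{-2M,\dots,2M\}$, and set $W(s):=w([s])$. The product in \eqref{eq:w} equals $W(k)$ for every $k\in\Z_q$.

\begin{lemma}\label{lem:w}
The function $w$ is even, and it is positive and log-concave on $\{-M,\dots,M\}$. Furthermore,
\begin{equation}\label{eq:selfdual}
W(s)=q^{-1/2}\sum_{|k|\le M}w(k)\,\omega^{ks}\qquad\text{for all }s\in\Z_q .
\end{equation}
\end{lemma}

\begin{proof}
We have $\cos tk-\cos tj=2\sin\frac{\pi(j+k)}q\sin\frac{\pi(j-k)}q$. For $|k|\le M<j\le 2M$, both angles lie in $(0,\pi)$, where the sine is positive and log-concave. This gives the first claim.

The right-hand side of \eqref{eq:selfdual} is the unitary Fourier transform $\widehat W(s)$, and it is a polynomial of degree at most $M$ in $\cos ts$. The function $W$ is also such a polynomial, so $\widehat W(j)=0$ for $M<j\le2M$. The two polynomials thus share $M$ distinct roots, and $\widehat W=cW$. Parseval's identity and $\widehat W(0)>0$ give $c=1$.
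\end{proof}

\subsection{Monotonicity properties}

Log-concavity of $w$ gives the lattice condition $\mathsf w(h\vee h')\mathsf w(h\wedge h')\ge \mathsf w(h)\mathsf w(h')$. By Holley's inequality, the law of $h$ is therefore stochastically increasing in any values at which it is pinned. The next lemma collects two standard consequences; compare \cite{CEP,She}.

\begin{lemma}\label{lem:basic}
Let $u,v$ be at distance $d$ in $\mathcal G$. Under $\phi_{\mathcal G}$, the law of $h_v-h_u$ is symmetric and log-concave, and its variance is at most $M^2d$.
\end{lemma}

\begin{proof}
Symmetry is clear, and the support is $\{-Md,\dots,Md\}$. Let $a_k$ be the total weight of $\{h_u=0,h_v=k\}$. Apply the four functions theorem \cite{AD} to the sets $\{h_u=0,h_v=k+1\}$ and $\{h_u=1,h_v=k\}$. It gives $a_{k+1}a_{k-1}\le a_k^2$.

Now fix $h_u=0$ and reveal the heights along a geodesic from $u$ to $v$. By monotonicity and invariance under adding constants, the conditional mean of $h_v$ is a $1$-Lipschitz function of the last value revealed. Given the earlier values, this value lies in an interval of length $2M$. Hence each of the $d$ martingale increments has variance at most $M^2$.
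\end{proof}

To compare different domains we use the FKG inequality for absolute values. This technique was developed for graph homomorphisms in \cite{BHM,DHLRR}, and for other height functions in \cite{LO,Kar}.

\begin{lemma}\label{lem:domain}
Let $M=1$. If $0\in D\subset D'$ are finite, then $\phi_D^0[h_0^2]^{1/2}\le\phi_{D'}^0[h_0^2]^{1/2}+1$.
\end{lemma}

\begin{proof}
Let $\phi_D^{01}$ be the model on the graph of edges meeting $D$, with $h\in\{0,1\}$ at the vertices outside $D$. The law of $h_0$ under $\phi^{01}_D$ lies stochastically between those of $h_0$ and $h_0+1$ under $\phi_D^0$. The quantile coupling gives
\[
\big|\phi_D^{01}[\xi_0^2]^{1/2}-\phi_D^0[h_0^2]^{1/2}\big|\le\tfrac12,\qquad\text{where }\xi:=|h-\tfrac12|.
\]
It remains to show that $\phi_D^{01}[\xi_0^2]$ increases with $D$.

Consider the Ising model on the same graph, with weight $x_*$ per disagreeing edge. Let $I_D(A)$ be the probability that the spins agree across every edge of $A$. Let $A(\xi)$ be the set of edges with an endpoint where $\xi>\frac12$. Summing over the signs of $h-\frac12$, we find that the law of $\xi$ is proportional to $\mathsf w(\xi)I_D(A(\xi))$. We have
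\[
A(\xi\vee\xi')=A(\xi)\cup A(\xi'),\qquad A(\xi\wedge\xi')\subset A(\xi)\cap A(\xi').
\]
Also $I_D$ is decreasing, and $I_D(A\cup A')I_D(A\cap A')\ge I_D(A)I_D(A')$ by Griffiths' second inequality. So the law of $\xi$ satisfies the FKG lattice condition.

Condition $\phi_{D'}^{01}$ on the decreasing event that $\xi=\frac12$ outside $D$. By FKG, this lowers the mean of $\xi_0^2$. The conditioned law of $\xi$ has density proportional to $I_{D'}(A(\xi))/I_D(A(\xi))$ with respect to its law under $\phi_D^{01}$. This density is increasing, again by Griffiths' second inequality. A second use of FKG finishes the proof.
\end{proof}

\subsection{The measure of slope zero}

A \emph{gradient Gibbs measure} is a law on functions $\Z^2\to\Z$ modulo constants, with all edge weights positive, whose conditional law in any finite set given the outside is proportional to the product of the edge weights. The potential $-\log w$ is convex and Lipschitz in the sense of \cite{She}. The variational principle and the planar uniqueness theorem of \cite[Chapters 6 and 9]{She} therefore give the following.

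\begin{thm}[Sheffield]\label{thm:sheffield}
For every subgroup $\mathcal L\subset\Z^2$ of finite index, there is exactly one $\mathcal L$-ergodic gradient Gibbs measure of slope zero. It is an extreme point of the set of all gradient Gibbs measures.
\end{thm}

By uniqueness, this measure $\mu$ does not depend on $\mathcal L$ and is invariant under all symmetries of the lattice.

It is convenient to turn the lattice by $45$ degrees. Let $\bL$ and $\bL^*$ be the sets of points of $\Z^2$ with even and odd coordinate sum, each with edges $(\pm1,\pm1)$. They are dual copies of the square lattice. Each unit square has one diagonal in $\bL$ and one in $\bL^*$. We identify the original lattice with $\bL$ in such a way that
\[
d_j=h_{(2j+2,0)}-h_{(2j,0)}.
\]
We identify $\bL^*$ with $\bL$ by the translation $(1,0)$, so that the corresponding increments on $\bL^*$ are
\[
d_j^*:=h_{(2j+1,0)}-h_{(2j-1,0)} .
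\]

Let $R:=[-2n,2n]\times[-2m,2m]$. Let $\phi^{\free}_{n,m}$ be the model on the graph $\bL\cap R$. Let $\phi^0_{n,m}$ be the model on $\bL^*$ with $h=0$ outside the interior of $R$. Write $\tau_i$ for the translation by $(2i,0)$. Convergence of measures will mean local convergence of the gradients.

\begin{lemma}\label{lem:limit}
For $\#\in\{\free,0\}$, the limit $\phi_n^\#:=\lim_m\phi^\#_{n,m}$ exists. The average of the measures $\tau_i\phi_n^\#$ over $|i|\le n/2$ converges to $\mu$ as $n\to\infty$. Moreover, $\mu$ is a limit of individual measures of the form $\tau_i\phi^{\free}_{n,m}$ with $|i|\le n/2$.
\end{lemma}

\begin{proof}
Consider the transfer matrix between consecutive even rows of the strip of width $4n$. It is indexed by the restrictions to one row of $M$-Lipschitz functions on the strip, taken modulo constants in the free case and vanishing on the sides in the other case. This is a finite set.

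The matrix is primitive. Indeed, the zero row can follow itself. Also, for $K$ large, truncating a function at the levels $\pm M(K-|y|)_+$ on row $y$ leaves row $0$ unchanged and joins it to zero rows above and below. By the Perron--Frobenius theorem, $\phi_n^\#$ exists and is invariant under the translation $(0,2)$.

Any limit point of the averages is a gradient Gibbs measure invariant under $\mathcal L:=(2\Z)^2$. By Lemma~\ref{lem:basic}, it satisfies $(h_{Nz}-h_0)/N\to0$ in $L^2$ as $N\to\infty$, for each $z\in\mathcal L$. Almost all of its ergodic components thus have slope zero. By Theorem~\ref{thm:sheffield}, it equals $\mu$.

Finally, the limit points of the measures $\tau_i\phi_n^{\free}$, with $|i|\le n/2$ and $n\to\infty$, form a compact set of gradient Gibbs measures. Its closed convex hull contains $\mu$. Since $\mu$ is extremal, it belongs to the set itself, by Milman's converse to the Krein--Milman theorem.
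\end{proof}

\section{The uncertainty principle}\label{sec:3}

We first derive Theorem~\ref{thm:uncertainty} from a duality identity and an operator inequality. These are then proved in Sections~\ref{sec:3.2} and~\ref{sec:3.3}.

\subsection{Proof of Theorem~\ref{thm:uncertainty}}

Fix $n$ and $m$, and let $J:=\{-n,\dots,n\}$. We work in the Hilbert space $\ell^2(\Z_q^J)$, with the Fourier transform defined by
\[
\Psi(s)=q^{-|J|/2}\sum_{p\in\Z_q^J}\widehat\Psi(p)\,\omega^{p\cdot s}.
\]

\begin{proposition}\label{prop:duality}
There is a unit vector $\Psi\in\ell^2(\Z_q^J)$ with the following two properties.
\begin{enumerate}
\item[(i)] If $s$ has law $|\Psi|^2$, then $([s_{j+1}-s_j])_{-n\le j<n}$ has the law of $(d_j)_{-n\le j<n}$ under $\phi^{\free}_{n,m}$.
\item[(ii)] If $p$ has law $|\widehat\Psi|^2$, then $([p_j])_{j\in J}$ has the law of $(d^*_j)_{j\in J}$ under $\phi^0_{n,m}$.
\end{enumerate}
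\end{proposition}

\begin{proposition}\label{prop:harper}
Let $U$ and $V$ be unitary operators on a finite-dimensional Hilbert space, with $VU=\omega UV$. Then $U+U^*+V+V^*\le4\rho$.
\end{proposition}

Let $(f_j)$ and $(g_j)$ be linked, with integers $a<b$ as in the definition. Take $n$ so large that $a$, $b$ and both supports lie in $(-n,n)$. Let $D_j$ be multiplication by $[s_{j+1}-s_j]$, and let $P_j$ be the Fourier multiplier $[p_j]$. Set
\[
U:=\prod_j e^{itf_jD_j},\qquad V:=\prod_j e^{itg_jP_j}.
\]
The factor $e^{itg_jP_j}$ acts only on the coordinate $s_j$. When $g_j$ is an integer, it replaces $s_j$ by $s_j+g_j$ in the argument of a function. In particular, $V$ commutes with $D_j$ whenever $g_j=g_{j+1}\in\Z$.

Since $e^{itD_j}=\omega^{s_{j+1}-s_j}$, we can write
\[
U=\omega^{s_b-s_a}\prod_j e^{it(f_j-\mathbf 1_{\{a\le j<b\}})D_j}.
\]
Every factor of the last product commutes with $V$, because the sequences are linked. On the other hand, $g_a=0$ and $g_b=1$ give $V\omega^{s_b-s_a}=\omega\cdot\omega^{s_b-s_a}V$. Hence $VU=\omega UV$.

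Put $X:=\sum_jf_jd_j$ and $Y:=\sum_jg_jd_j^*$. The two propositions yield
\[
\phi^{\free}_{n,m}[\cos tX]+\phi^0_{n,m}[\cos tY]=\tfrac12\big\langle\Psi,(U+U^*+V+V^*)\Psi\big\rangle\le2\rho .
\]
The function $F(y):=\cos(\min\{\sqrt y,\pi\})$ is convex and non-increasing on $[0,\infty)$, and $F(y)\le\cos\sqrt y$. By Jensen's inequality,
\[
F\Big(\frac{t^2}2\big(\phi^{\free}_{n,m}[X^2]+\phi^0_{n,m}[Y^2]\big)\Big)\le\rho .
\]
By \eqref{eq:kappa}, this means that
\begin{equation}\label{eq:finite}
\phi^{\free}_{n,m}[X^2]+\phi^0_{n,m}[Y^2]\ge2\kappa .
\end{equation}

Translating both sequences by the same amount keeps them linked. We may therefore let $m\to\infty$ in \eqref{eq:finite}, average over the translations by $|i|\le n/2$, and let $n\to\infty$. Lemma~\ref{lem:limit} gives the theorem. \qed

\subsection{Proof of Proposition~\ref{prop:duality}}\label{sec:3.2}

The proof uses twice the following consequence of $q=4M+1$:
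\begin{equation}\label{eq:four}
\text{a sum of at most four integers from $[-M,M]$ is divisible by $q$ only if it is zero.}
\end{equation}

\paragraph{The primal side.}
Consider spins $s_u\in\Z_q$ on $\bL\cap R$, with weight $\prod_{uv}W(s_u-s_v)$. In a configuration of positive weight, $|[s_u-s_v]|\le M$ on each edge. Every bounded face has four edges, so by \eqref{eq:four} the numbers $[s_u-s_v]$ sum to zero around it. They are therefore the gradient of an integer-valued function $h$. It follows that
\begin{equation}\label{eq:spins}
\text{$h$ has law $\phi^{\free}_{n,m}$, and $s$ is $h$ modulo $q$ with a uniform global shift.}
\end{equation}
Since $|d_j|\le2M$, we have $d_j=[s_{(2j+2,0)}-s_{(2j,0)}]$.

Let $R^-:=[-2n,2n]\times[-2m,0]$. For $s\in\Z_q^J$, let $Z(s)$ be the partition function of the spin model on $\bL\cap R^-$ with spin $s_j$ at $(2j,0)$. No edge lies on the horizontal axis or crosses it, and the two halves of $R$ are mirror images. So the law of the spins on the axis is proportional to $Z(s)^2$. Thus $\Psi:=Z/\|Z\|$ satisfies (i).

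\paragraph{The dual side.}
Orient each edge $e$ of $\bL\cap R^-$ upwards, from $e^-$ to $e^+$. By \eqref{eq:selfdual},
\[
W(s_{e^+}-s_{e^-})=q^{-1/2}\sum_{|k_e|\le M}w(k_e)\,\omega^{k_e(s_{e^+}-s_{e^-})}.
\]
Think of $k$ as a flow. Summing over the spin at a vertex below the axis forces the divergence of $k$ at that vertex to be divisible by $q$. By \eqref{eq:four}, it is zero. The flow arriving at $(2j,0)$ has absolute value at most $2M$, so it is determined by its residue modulo $q$. Consequently
\begin{equation}\label{eq:flows}
\widehat\Psi(p)=c\sum_k\prod_e w(k_e),
\end{equation}
where $c>0$ does not depend on $p$. The sum runs over the integer flows that are divergence-free below the axis and bring the amount $[p_j]$ to $(2j,0)$, for each $j\in J$.

Attach to each vertex $(2j,0)$ an upward half-line carrying the flow $[p_j]$. The flow is now divergence-free at every vertex. Hence there is a unique integer-valued function $h$ on the faces which vanishes on the face lying below $R^-$, and whose jump across each edge, from left to right, is the flow on that edge.

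The points of $\bL^*$ on the left, bottom and right sides of $R^-$ all lie in the face where $h=0$. The other points of $\bL^*\cap R^-$ correspond bijectively to the remaining faces. The jump across the $j$-th half-line is $d_j^*$.

The sum in \eqref{eq:flows} is thus the partition function of the height model on $\bL^*\cap R^-$, with $h=0$ on three sides and with $d^*_j=[p_j]$ for all $j$. These increments determine the heights on the axis. By the mirror symmetry, $|\widehat\Psi(p)|^2$ is proportional to $\phi^0_{n,m}[d^*_j=[p_j]\text{ for all }j]$. Since $|d_j^*|\le2M$, this proves (ii). \qed

\subsection{Proof of Proposition~\ref{prop:harper}}\label{sec:3.3}

The operator $H:=U+U^*+V+V^*$ is Harper's operator, whose norm has been studied extensively \cite{Cha,BZ}. We prove the two bounds that we need.

\paragraph{The case $q>5$.}
Put $A:=U+U^*$, $B:=V+V^*$, $A':=(U-U^*)/i$, $B':=(V-V^*)/i$ and $\tau:=\tan(\pi/q)<1$. For $\ep,\delta\in\{\pm1\}$, we have
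\[
V^\delta U^\ep=\omega^{\ep\delta}U^\ep V^\delta\qquad\text{and}\qquad -\ep\delta(1-\omega^{\ep\delta})=i\tau(1+\omega^{\ep\delta}).
\]
Expanding both sides, we get $A'B'-B'A'=i\tau(AB+BA)$. Also $A^2+A'^2=B^2+B'^2=4$. Therefore
\[
0\le(A'+iB')^*(A'+iB')+\tfrac{1-\tau}2(A-B)^2=8-\tfrac{1+\tau}2(A+B)^2 .
\]
This gives $H\le4(1+\tau)^{-1/2}$.

\paragraph{The case $q=5$.}
The operator $V^5$ commutes with $U$. Let $e$ be a common eigenvector, with $Ue=e^{i\alpha}e$ and $V^5e=e^{i\beta}e$. The vectors $V^je$, for $0\le j\le4$, are eigenvectors of $U$ with distinct eigenvalues $e^{i(\alpha-jt)}$. Their span is invariant under $U$, $V$ and their adjoints, and the whole space is an orthogonal sum of such spans.

On one of them, $\lambda-H$ is a cyclic tridiagonal matrix with diagonal entries $y_j:=\lambda-2\cos(\alpha-jt)$, $j\in\Z_5$. Expanding its determinant over permutations gives
\[
\det(\lambda-H)=\prod_jy_j-\sum_jy_jy_{j+1}y_{j+2}+\sum_jy_j-2\cos\beta .
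\]
Using $2\cos t=x_*$ and $2\cos2t=-1-x_*$, we compute
\[
\prod_jy_j=\lambda^5-5\lambda^3+5\lambda-2\cos5\alpha,\qquad
\sum_jy_jy_{j+1}y_{j+2}=5\lambda^3-5(1-x_*)\lambda,\qquad \sum_jy_j=5\lambda .
\]
We obtain Chambers' relation
\[
\det(\lambda-H)=\lambda\big(\lambda^2(\lambda^2-10)+15-5x_*\big)-2\cos5\alpha-2\cos\beta .
\]
For $\lambda\ge3$, the right-hand side is at least $3(6-5x_*)-4>0$. So every eigenvalue of $H$ is smaller than $3=4\rho$. \qed

\section{Proofs of the theorems}\label{sec:4}

\subsection{Two auxiliary estimates}

Write $\gamma(z):=\mu[(h_z-h_0)^2]$ and $\gamma_n:=\mu[(d_0+\dots+d_{n-1})^2]$. Let $\nu$ be the spectral measure of the stationary sequence $(d_j)$. It is the finite measure on $[-\pi,\pi)$ such that $\mu[d_0d_j]=\int e^{ijk}\,d\nu(k)$. The first lemma bounds $\gamma$ from below in terms of $\nu$.

\begin{lemma}\label{lem:RP}
For all integers $n\ge1$ and $y$, in the coordinates of $\bL$,
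\[
\gamma(2n,2y)\ \ge\ \gamma_n\ \ge\ \Big(2-\frac1{n+1}\Big)\int\frac{d\nu(k)}{k^2+n^{-2}} .
\]
\end{lemma}

\begin{proof}
Under $\phi^{\free}_{n,m}$, the two halves of $R$ are conditionally independent given the heights on the axis, and their conditional laws are mirror images. Together with Lemma~\ref{lem:limit}, this shows that $\mu$ is reflection positive in the horizontal axis. By symmetry, the same holds for the reflection $\theta$ in any vertical line with integer abscissa. That is, $\mu[F\cdot\theta F]\ge0$ for every real local function $F$ of the height differences on one closed side of the line.

Take $F=h_{(0,2y)}-h_{(0,0)}$ and the line of abscissa $n$. Then $\mu[F\cdot\theta F]=\gamma(2n,2y)-\gamma(2n,0)$, which proves the first inequality.

Next take $F=d_0$ and the line of abscissa $j+1$, where $j\ge1$. Then $\theta F=-d_j$, so
\[
\gamma_{j+1}-2\gamma_j+\gamma_{j-1}=2\mu[d_0d_j]\le0 .
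\]
Thus $j\mapsto\gamma_j$ is concave. Let $r:=n/(n+1)$. The geometric law $(1-r)r^j$, $j\ge0$, has mean $n$. Since $\gamma_j=\int\frac{1-\cos jk}{1-\cos k}\,d\nu(k)$, Jensen's inequality gives
\[
\gamma_n\ge\sum_{j\ge0}(1-r)r^j\gamma_j=\int\frac{r(1+r)}{(1-r)^2+2r(1-\cos k)}\,d\nu(k).
\]
To conclude, use $2(1-\cos k)\le k^2$ and $(1-r)^2/r\le n^{-2}$.
\end{proof}

The second lemma provides linked sequences at every large scale. We write $\hat f(k):=\int f(y)e^{-iky}dy$.

\begin{lemma}\label{lem:test}
For every $\ep>0$, there are real functions $f,g\in C_c^\infty(\R)$ and $\ell_0\ge1$ such that the sequences $f(j/\ell)$ and $g(j/\ell)$ are linked for all real $\ell\ge\ell_0$, and
\[
\int_0^\infty k\,\big(|\hat f(k)|^2+|\hat g(k)|^2\big)\,dk\le2\pi(1+\ep).
\]
\end{lemma}

\begin{proof}
Let $\Phi$ map the upper half-plane conformally onto the unit square, with $\Phi(\infty)=0$. Let $r_1<r_2<r_3$ be the preimages of the corners $1$, $1+i$ and $i$. Choose a smooth function $\chi$ on $[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and satisfies $\chi'^2\le1+\ep$. Let $f$ and $g$ be the boundary values of $\chi(\operatorname{Re}\Phi)$ and $\chi(\operatorname{Im}\Phi)$.

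The map $\Phi$ extends analytically across $\R\setminus\{r_1,r_2,r_3\}$. Both $f$ and $g$ are constant near each $r_i$ and vanish near infinity. Hence they belong to $C_c^\infty(\R)$. For some $\delta\in(0,1)$,
\begin{align*}
f&=1\text{ on }[r_1-\delta,r_2+\delta],& f&=0\text{ on }[r_3-\delta,\infty),\\
g&=0\text{ on }(-\infty,r_1+\delta],& g&=1\text{ on }[r_2-\delta,r_3+\delta].
\end{align*}
So for $\ell\ge1/\delta$ the sequences are linked, with $a=\lfloor\ell r_1\rfloor$ and $b=\lfloor\ell r_2\rfloor$.

By conformal invariance, $\operatorname{Re}\Phi$ has Dirichlet energy $1$, so $\chi(\operatorname{Re}\Phi)$ has energy at most $1+\ep$. This bounds the energy of the harmonic extension of $f$, which equals $\frac1\pi\int_0^\infty k|\hat f(k)|^2dk$. The same argument applies to $g$.
\end{proof}

\subsection{Variance of the height function}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
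Fix $\ep>0$ and take $f,g,\ell_0$ from Lemma~\ref{lem:test}. Set $S:=|\hat f|^2+|\hat g|^2$, which is even and bounded, and $A:=2\pi(1+\ep)$. Constants below may depend on $\ep$ and $M$.

By Poisson summation and the rapid decay of $\hat f$,
\[
\sum_jf(j/\ell)e^{-ijk}=\ell\sum_{m\in\Z}\hat f\big(\ell(k+2\pi m)\big)=\ell\hat f(\ell k)+O(\ell^{-2}),
\]
uniformly in $|k|\le\pi$ and $\ell\ge1$. The same holds for $g$. Theorem~\ref{thm:uncertainty} therefore gives
\begin{equation}\label{eq:onescale}
\int\ell^2S(\ell k)\,d\nu(k)\ge2\kappa-C/\ell\qquad\text{for all }\ell\ge\ell_0 .
\end{equation}

Define $\eta>0$ by $\eta^2\|S\|_\infty=\ep A$. For every $k$ and $n$,
\[
\int_0^{\eta n}\ell\,S(\ell k)\,d\ell\le\min\Big\{\frac A{k^2},\ \ep An^2\Big\}\le\frac{(1+\ep)A}{k^2+n^{-2}} .
\]
Integrating \eqref{eq:onescale} against $d\ell/\ell$ over $[\ell_0,\eta n]$, we get for large $n$
\[
2\pi(1+\ep)^2\int\frac{d\nu(k)}{k^2+n^{-2}}\ge2\kappa\log n-C' .
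\]
Since $\ep$ is arbitrary, Lemma~\ref{lem:RP} shows that $\liminf_n\gamma_n/\log n\ge2\kappa/\pi$.

Up to a symmetry of the lattice, every $z\in\bL$ is equal or adjacent to a point $(2n,2y)$ with $n\ge|y|$. By Lemma~\ref{lem:RP}, $\gamma(z)^{1/2}\ge\gamma_n^{1/2}-M$. As $\log n=\log\|z\|+O(1)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rsos}]
For $M=1$, the constant of Theorem~\ref{thm:main} is
\[
\frac{2\kappa}\pi=\frac{25}{2\pi^3}\big(\arccos\tfrac34\big)^2=0.2105\ldots
\]
This gives the first claim.

Suppose that $\phi^0_{D_k}[h_0^2]$ is bounded along a subsequence. By Lemma~\ref{lem:domain} and translation invariance, $\phi_D^0[h_u^2]$ is then bounded uniformly in the finite set $D$ and the vertex $u$. Lemma~\ref{lem:limit}, with $\#=0$, implies that $\gamma$ is bounded. This contradicts the first claim.
\end{proof}

\subsection{The spin model}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
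We return to the usual coordinates on $\Z^2$.

\paragraph{Step 1: decay.}
Let $a_k:=\mu[h_z-h_0=k]$. By Lemma~\ref{lem:basic} and the last part of Lemma~\ref{lem:limit}, this law is symmetric, unimodal and log-concave. Put $K:=\lceil1/a_0\rceil$. Unimodality gives $a_K\le1/(2K+1)\le a_0/2$, and log-concavity then gives $a_k\le a_02^{-\lfloor|k|/K\rfloor}$. Hence $\gamma(z)\le Ca_0^{-2}$. Summing by parts,
\[
|1-\omega|\,|G(z)|\le\sum_k|a_k-a_{k-1}|=2a_0\le C'\gamma(z)^{-1/2}.
\]
The upper bound on $G$ now follows from Theorem~\ref{thm:main}.

\paragraph{Step 2: spin correlations dominate gradient correlations.}
Consider the finite spin model in \eqref{eq:spins}, with expectation $\mathbb E$. Write $[s_u]=\sigma_ur_u$, where $r_u:=|[s_u]|$ and $\sigma_u\in\{-1,0,1\}$ is the sign.

Condition on $r$. An edge $uv$ with $r_u,r_v\ne0$ has weight $W(r_u-r_v)$ if its signs agree, and $W(r_u+r_v)$ otherwise. The second weight is at most the first, since $|[r_u+r_v]|\ge|r_u-r_v|$. The non-zero signs thus form a ferromagnetic Ising model without field, possibly with infinite couplings. In particular $\mathbb E[\sigma_u\sigma_v\mid r]\ge0$ for all $u,v$.

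Invariance under global shifts gives $\mathbb E[\cos t(s_u+s_v)]=0$. Therefore
\[
\mathbb E[\cos t(s_u-s_v)]=2\,\mathbb E[\sin ts_u\,\sin ts_v]\ge2\sin^2(\pi/q)\,\mathbb E[\sigma_u\sigma_v]\ge0 .
\]
Given $r$, the gradient $\nabla_eh=[s_{u'}-s_u]$ on an edge $e=uu'$ is an odd function of the two signs. It can thus be written as $\alpha\sigma_u+\beta\sigma_{u'}$, with $\alpha,\beta$ depending only on $r$ and bounded by $2M$. Hence
\[
|\mathbb E[\nabla_eh\,\nabla_{e'}h]|\le4M^2\sum_{u\in e,\ v\in e'}\mathbb E[\sigma_u\sigma_v].
\]
Passing to the limit with Lemma~\ref{lem:limit}, we obtain $G\ge0$ and
\begin{equation}\label{eq:domination}
|\mu[\nabla_eh\,\nabla_{e'}h]|\le C\sum_{u\in e,\ v\in e'}G(u-v).
\end{equation}

\paragraph{Step 3: divergence of the susceptibility.}
Suppose that $\sum_zG(z)<\infty$. By \eqref{eq:domination}, the horizontal and vertical gradients of $h$ have continuous spectral densities $S_1$ and $S_2$ on $[-\pi,\pi]^2$. Put $\lambda_i:=2-2\cos k_i$. Computing the spectral density of $\nabla_1\nabla_2h$ in two ways gives $\lambda_2S_1=\lambda_1S_2$.

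It follows that $S_1(0,k_2)=0$ for $k_2\ne0$, so $S_1(0)=0$ by continuity. In the same way $S_2(0)=0$. Thus, as $k\to0$ with $k_1\ne0$,
\[
\frac{S_1}{\lambda_1}=\frac{S_1+S_2}{\lambda_1+\lambda_2}=o(|k|^{-2}).
\]
Consequently
\[
\mu[(h_{(n,0)}-h_0)^2]=\int_{[-\pi,\pi]^2}(2-2\cos nk_1)\,\frac{S_1+S_2}{\lambda_1+\lambda_2}\,\frac{dk}{4\pi^2}=o(\log n),
\]
which contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
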